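\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\sm}{\mathrm{sm}}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{ex}{Example}
\newtheorem{dfn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Dual Complexes, SYZ Geometry and the Topology of Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in each dimension only finitely many homotopy types occur
as links of points in the base of a maximal degeneration of Calabi-Yau
manifolds. More generally, the dual complexes of log Calabi-Yau pairs of
bounded dimension and index have finitely many homotopy types. We also
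prove that the base of every maximal degeneration of simply connected
fourfolds with holonomy $\mathbf{SU}(4)$ is homeomorphic to $S^4$, as
predicted by Gross-Wilson and Kontsevich-Soibelman. The first result
comes from a transfer argument along a fibration by Fano varieties. The
second comes from Taubes's theorem on homology cobordisms of the
Poincar\'e sphere.
\end{abstract}

\section{Introduction}

Which spaces can be the base of an SYZ fibration, and which vertices can
they have? According to Strominger, Yau and Zaslow \cite{syz}, a
Calabi-Yau $n$-fold near a large complex structure limit is fibered by
small special Lagrangian tori. Gross-Wilson \cite{GW} and
Kontsevich-Soibelman \cite{KS1} conjectured that the Ricci-flat metrics
collapse onto the base $B$ of the fibration, that $B$ carries a
Monge-Amp\`ere metric away from codimension two, and that $B$ is
homeomorphic to $S^n$ when the $n$-fold is simply connected with holonomy
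$\mathbf{SU}(n)$. Kontsevich and Soibelman \cite{KS2} also proposed an
algebraic description of $B$. It is the \emph{essential skeleton} of the
degeneration, which is the dual complex of the central fiber of a minimal
model \cite{NX}. Throughout this paper, the base means this polyhedron.

Much is now known on the metric side. By the work of Li \cite{Li} and
Blum-Liu \cite{BL}, the fibration exists on most of the volume. In
dimension three, Loftin, Yau and Zaslow \cite{LYZ} constructed
Monge-Amp\`ere metrics near a ``Y'' vertex, and Heller, Ouyang and Pedit
\cite{HOP} found examples with integral monodromy. Both constructions
begin with the fact that a vertex is a cone over $S^2$. In higher
dimensions this starting point is itself in question. The link of a
vertex is the dual complex of a log Calabi-Yau pair. It need not be a
sphere, and Koll\'ar and Xu \cite{KX} asked whether it is always a finite
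quotient of one.

Koll\'ar and Xu determined the rational cohomology of these complexes and
controlled their fundamental groups. They answered their question for
pairs of dimension at most four. They also showed that $B$ is a sphere for
$n\le3$, and for $n=4$ if the central fiber of a minimal model has simple
normal crossings. The fundamental group was studied further in
\cite{Braun,Mor}, and special classes of pairs in \cite{Mau,MM}. In general
the obstacle is torsion in homology, which Hodge theory does not see. To
our knowledge, it was not known in any dimension above four that the
torsion, or even the set of primes occurring in it, is bounded.

Our main result (Theorem \ref{finite}) is that \emph{the dual complexes of
log Calabi-Yau pairs of bounded dimension and index have finitely many
homotopy types}. So in every dimension the links of vertices belong to a
finite list up to homotopy, although the pairs do not form a bounded
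family. In particular, there is an integer $N(n)$ such that every
$n$-dimensional base is a $\Z[1/N(n)]$-homology manifold.

We then remove the normal crossing hypothesis in dimension four:
\emph{the base of any maximal degeneration of simply connected fourfolds
with holonomy $\mathbf{SU}(4)$ is homeomorphic to $S^4$} (Theorem
\ref{four}). The same method shows that the link of a vertex in a
five-dimensional base is a finite quotient of a topological $4$-sphere
(Theorem \ref{five}). We do not prove the sphere conjecture for $n\ge5$.

The paper is organized as follows. Section 2 recalls dual complexes and
gives two examples. In Section 3 we study the maps of dual complexes
induced by rationally connected fibrations and by finite covers. In
Section 4 we fiber an arbitrary pair by bounded Fano varieties and put a
log Calabi-Yau structure on the base of the fibration. Section 5 proves
the finiteness theorem, and Section 6 treats dimension four.

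\begin{rem}
A Fano fibration splits the dual complex into a horizontal and a vertical
part. The horizontal part has a bounded number of cells. The vertical
part does not, but its homology is that of a pair of lower dimension. The
danger is that the two are attached by a map of large degree. The key
point is that a horizontal boundary divisor contains a multisection of
bounded degree. As a consequence, a bounded integer kills the image of the
vertical homology in positive degrees. This resembles the argument of
Bloch and Srinivas \cite{BS}. The use of Mori fiber spaces to study dual
complexes goes back to \cite{KX,Mau}.
\end{rem}

\section{Dual Complexes and Vertices}

We work over $\co$ and use the terminology of \cite{Kol}. Homology has
integer coefficients unless stated otherwise. We abbreviate simple normal
crossing to snc.

\subsection{Log Calabi-Yau Pairs}

\begin{dfn}
A \emph{log Calabi-Yau pair of index $r$} is a projective log canonical
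pair $(X,\Delta)$ with $\Delta\ge0$ and $r(K_X+\Delta)\sim0$. We do not
require $r$ to be minimal.
\end{dfn}

Suppose $(X,\Delta)$ is dlt, and let $A$ be a union of components of
$\Delta^{=1}$. A \emph{stratum} of $A$ is an irreducible component of an
intersection of components of $A$. Strata are normal, and every point of
$A$ lies in a unique smallest one. The \emph{dual complex} $\D(A)$ is the
regular cell complex with a $k$-simplex for each stratum of codimension
$k+1$ in $X$. We put $\D(X,\Delta)=\D(\Delta^{=1})$, passing first to a
dlt modification if necessary. Up to PL homeomorphism this is invariant
under crepant birational maps \cite{dFKX}. The pair is \emph{maximal} if
$\dim\D(X,\Delta)=\dim X-1$.

Let $(X,\Delta)$ be a dlt log Calabi-Yau pair of index $r$, with dual
complex $\D$ of dimension $d\geq 0$. We use three known facts.

\begin{itemize}
\item[(D1)] By adjunction, each stratum $S$ underlies a dlt log Calabi-Yau
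pair $(S,\Delta_S)$ of index $2r$, and of index one if $r=1$. Its dual
complex is the link of the cell of $S$ \cite[Ch.~4]{Kol}.
\item[(D2)] $\D$ has pure dimension $d$. It is connected or consists of
two points, and $H_i(\D,\Q)=0$ for $0<i<d$ \cite[Thm.~2]{KX}.
\item[(D3)] If $d\ge2$, then $\pi_1(\D)$ is finite, and there is a natural
surjection $\pi_1(X^{\sm})\to\pi_1(\D)$. The dual complex of the
corresponding quasi-\'etale cover of $(X,\Delta)$ is the universal cover
of $\D$, with its group of deck transformations. See \cite[Thm.~2]{KX},
and \cite{Braun} for finiteness.
\end{itemize}

By (D1) and (D2), $\D$ is a normal pseudomanifold, possibly with boundary.
For $d\ge1$ the group $H_d(\D)$ is therefore zero or is generated by a
fundamental cycle. If the pair is maximal of index one, then $\D$ has no
boundary and is oriented by the iterated residues of the volume form. In
that case it is a rational homology sphere. By (D3), every finite cover
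of $\D$ is the dual complex of a pair with the same dimension and index
when $d\ge 2$.

\subsection{The Base of a Degeneration}

Let $X_t$ be a smooth projective family of $n$-folds with trivial
canonical bundle over a punctured algebraic curve. After a finite base
change, it extends to a projective family $\X$ with reduced central fiber
$X_0$, such that $(\X,X_0)$ is dlt and $K_{\X}\sim0$ near $X_0$. The
degeneration is \emph{maximal} if the \emph{base} $B=\D(X_0)$ has
dimension $n$. In this case $B$ is a closed pseudomanifold, and
$H^i(B,\Q)=0$ whenever $H^i(X_t,\mathcal O)=0$; see \cite{NX,KX}. Every
stratum of $X_0$ is a maximal log Calabi-Yau pair of index one, and its
dual complex is the link of the corresponding cell of $B$.

\begin{ex}\label{toric}
The dual complex of a toric pair of dimension $n$ is $S^{n-1}$. Dividing
by a finite group $G\subset\mathbf{SL}(n,\Z)$ gives a maximal pair of
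index one with dual complex $S^{n-1}/G$. For a prime $p\ge5$, the
action of $\Z/p$ on $\Z[e^{2\pi i/p}]$ produces a lens space in dimension
$n=p-1$. So the primes that occur as torsion do grow with $n$.
\end{ex}

\begin{ex}\label{hyper}
Let $E_t=\co^*/t^{\Z}$. The involution
$(z_0,z_1,\dots,z_4)\mapsto(-z_0,z_1^{-1},\dots,z_4^{-1})$ acts freely on
$E_t^5$ and preserves the volume form. The quotient degenerates with base
$S^1\times(T^4/\pm1)$. Thus the base need not be a manifold, even though
$X_t$ is smooth.
\end{ex}

\section{Maps of Dual Complexes}

Let $A$ and $A'$ be divisors as in Section 2.1; snc divisors are a special
case. A morphism $f:A\to A'$ sends a stratum $S$ to the smallest stratum
containing $f(S)$. This preserves inclusions, so it defines a map
$\D(A)\to\D(A')$ on barycentric subdivisions. The construction respects
composition up to homotopy. Indeed, two maps are homotopic if both send
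each closed cell into the closed cell prescribed by a given
order-preserving rule.

\begin{lem}\label{res}
Let $(Y,\Delta)$ be $\Q$-factorial and dlt, and let $A$ be a union of
components of $\Delta^{=1}$. Let $\mu:\tilde Y\to Y$ be a resolution such
that $\tilde A=\mu^{-1}(A)$ is an snc divisor. Then
$\D(\tilde A)\to\D(A)$ is a homotopy equivalence.
\end{lem}

\begin{proof}
This is contained in \cite{dFKX}. If $Y$ is smooth and $A$ is snc, it is
the birational invariance of the boundary complex \cite{Th}. So in general
we may choose $\mu$ to be a log resolution of $(Y,A)$ that is an
isomorphism over the snc locus. Give coefficient $1$ to the components of
$\tilde A$, and $1-\epsilon$ to the other exceptional divisors. The minimal
model program over $Y$ contracts all exceptional divisors and ends with
$Y$. The divisor $\mu^*A$ is numerically trivial over $Y$ and has support
$\tilde A$. Hence $\D(\tilde A)$ collapses onto $\D(A)$ by
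\cite[Cor.~22]{dFKX}.
\end{proof}

The next proposition extends a theorem of de Fernex, Koll\'ar and Xu from
curves to arbitrary bases. Brown and Foster \cite{BF} proved a closely
related statement for Berkovich spaces.

\begin{prop}\label{rc}
Let $g:Y\to Z$ be a surjective morphism of smooth projective varieties
with rationally connected general fiber. Suppose $E\subset Z$ and
$V=g^{-1}(E)$ are snc divisors. Then $\D(V)\to\D(E)$ induces an
isomorphism on homology.
\end{prop}

\begin{proof}
By Lemma \ref{res} and \cite{AK}, we may assume that $g$ is toroidal with
respect to snc divisors $C_Z\supset E$ and $C_Y\supset C=g^{-1}(C_Z)$.
Restriction of monomial valuations gives a map
$\phi:\D(C)\to\D(C_Z)$, which is linear on the cones over the cells. Let
$O\subset\D(C_Z)$ be the open set where some component of $E$ has positive
weight. Then $O$ retracts to $\D(E)$, and $\phi^{-1}(O)$ retracts to
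$\D(V)$. Under these retractions $\phi$ is homotopic to our map. By the
Vietoris-Begle theorem, it suffices to show that the fibers of $\phi$ are
acyclic.

The map $\phi$ becomes simplicial after rational subdivision, so it is
enough to consider the fiber over a rational point. After toroidal
modifications of $Y$ and $Z$, this point is a vertex, corresponding to a
divisor $P\subset Z$. The fiber is then the dual complex of the part of
$C$ lying over the generic point of $P$.

Restrict $g$ to a general curve germ transverse to $P$. We obtain a smooth
total space, an snc reduced central fiber, and rationally connected
general fibers. The dual complex of this central fiber is contractible
\cite[Thm.~4]{dFKX}. The fiber of $\phi$ is its quotient by the finite
group through which monodromy along $P$ permutes the strata. The quotient
of a finite acyclic complex by a finite group of cellular automorphisms
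is acyclic \cite[Ch.~III]{Bre}.
\end{proof}

\begin{prop}\label{transfer}
Let $h:W\to Z$ be a generically finite morphism of degree $m$ between
smooth projective varieties. Suppose $E\subset Z$ and $E_W=h^{-1}(E)$ are
snc divisors. Then the cokernel of $H_*(\D(E_W))\to H_*(\D(E))$ is killed
by $m!$.
\end{prop}

\begin{proof}
Replace $W$ by an equivariant resolution of its Galois closure. The Galois
group $G$ has order dividing $m!$. Let $\mathcal V(Z)$ be the space of real
valuations of $\co(Z)$ that are trivial on $\co$ and take the value one on
a local equation of $E$ at their center. Define $\mathcal V(W)$ in the same
way, using $h^*E$. Since $G$ is transitive on the extensions of a
valuation, $\mathcal V(W)/G=\mathcal V(Z)$.

These spaces have canonical strong deformation retractions onto $\D(E_W)$
and $\D(E)$ \cite{Th}. The first is $G$-equivariant, so
$\D(E_W)/G\to\D(E)$ is a homotopy equivalence. The transfer for a finite
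group action \cite[Ch.~III]{Bre} shows that $|G|$ kills the cokernel.
\end{proof}

\section{Fano Fibrations}

Fix $n$ and $r$. In this section and the next, a number is \emph{bounded}
if it has an upper bound depending only on $n$ and $r$.

Let $(X,\Delta)$ be a log Calabi-Yau pair of dimension at most $n$ and index
$r$, with nonempty dual complex. Take a $\Q$-factorial dlt modification,
and then a terminalization of the underlying variety. The crepant boundary
is effective and nonzero, so the canonical class is not pseudoeffective.
The minimal model program \cite{BCHM} then leads to a Mori fiber space.
None of these steps changes the index or the PL type of the dual complex.
So we may assume that there is a fibration
$$f:X\to Z,\qquad \dim Z<\dim X,$$
whose generic fiber $F$ is a terminal Fano variety over $K=\co(Z)$. The
base may be a point. Write $\Delta_F=\Delta|_F$.

\subsection{The Generic Fiber}

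We recall the canonical bundle formula \cite{Amb,Kol07,FG}. Let $Z'$ be a
birational model of $Z$. The \emph{discriminant} $\Theta_{Z'}$ has
coefficient $1-c$ along a prime divisor $P$, where $c$ is the log canonical
threshold of the pullback of $P$ over its generic point. The \emph{moduli
part} is
$$M_{Z'}=-K_{Z'}-\Theta_{Z'}.$$
Up to linear equivalence, the b-divisor $rM$ depends only on
$(F,\Delta_F)$, and it commutes with finite extensions of $K$. For a log
smooth family with unipotent monodromy along an snc boundary, $M$ is the
canonical extension of a Hodge line bundle. It then commutes with pullback
along any map that meets the interior of the base. Bakker, Filipazzi,
Mauri and Tsimerman \cite{BFMT} proved that $M$ is always b-semiample.

\begin{lem}\label{fiber}
There is a bounded integer $m\ge2$, divisible by $r$, with the following
properties.
\begin{itemize}
\item[(a)] $(F,\Delta_F)$ has a log resolution over $K$ whose boundary has
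at most $m$ strata. In each boundary component, the closed points of
degree at most $m$ are dense.
\item[(b)] On a suitable model $Z'$ of $Z$ to which $M$ descends, $mM_{Z'}$
is Cartier and base point free.
\end{itemize}
\end{lem}

\begin{proof}
Terminal Fano varieties of dimension at most $n$ form a bounded family
\cite{Bir21}. So for a bounded multiple $s$ of $r$, the system $|-sK_F|$
embeds $F$ over $K$ with bounded degree, and $s\Delta_F$ is a hyperplane
section. Thus $(F,\Delta_F)$ is given by a $K$-point of a fixed scheme of
finite type over $\co$.

By Noetherian induction, all such points lie on finitely many smooth
locally closed subvarieties $H$. We may arrange that the family over each
$H$ consists of log Calabi-Yau pairs of index $r$ and has a simultaneous
log resolution. Pull this resolution back to $K$. The number of its strata
and their degrees in a projective embedding are bounded. Cutting with
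linear spaces over $K$ proves (a).

For each $H$, choose a finite \'etale cover $H_1$ over which the monodromy
at infinity is unipotent, and an snc compactification $\bar H_1$. By
\cite{BFMT}, some multiple $m_0M_{\bar H_1}$ is Cartier and free. As there
are finitely many $H$, one multiple $m_0$ of $r$ serves for all of them.

The $K$-point lifts to $H_1$ over a Galois extension $K_1/K$ of bounded
degree. On a smooth model of $K_1$ mapping to $\bar H_1$, the pullback of
$m_0M$ is linearly equivalent to the pullback of $m_0M_{\bar H_1}$. It is
therefore Cartier and free. Taking norms of sections shows that
$m_0[K_1:K]M$ is Cartier and free on a model of $Z$.
\end{proof}

\subsection{Separating the Vertical Part}

Call a subvariety \emph{horizontal} if it dominates $Z$, and
\emph{vertical} otherwise. We use the same words for valuations.

\begin{prop}\label{model}
After a birational modification of $Z$, there is a $\Q$-factorial dlt model
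$(Y,\Delta_Y)$, crepant birational to $(X,\Delta)$, and a morphism
$g:Y\to Z$ with the following properties.
\begin{itemize}
\item[(a)] The union $V$ of the vertical components of $\Delta_Y^{=1}$
equals $g^{-1}(Z_0)$, where $Z_0$ is the support of an effective
$\Q$-Cartier divisor.
\item[(b)] Every vertical log canonical center lies in $V$.
\item[(c)] The number of horizontal strata is bounded. In each horizontal
component of $\Delta_Y^{=1}$, the multisections of bounded degree are
dense.
\end{itemize}
\end{prop}

\begin{proof}
Extend the resolution of Lemma \ref{fiber}(a) to a log resolution of
$(X,\Delta)$. Some intersections of horizontal components of coefficient
one may have vertical components. Blow these up, in order of increasing
dimension; this does not change the generic fiber. Now run the usual
minimal model program over $X$ that produces a dlt modification
$(Y_1,\Delta_1)$. It preserves the strata of the reduced boundary at their
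generic points. So (b) and (c) hold on $Y_1$.

Let $V_1$ be the vertical part of $\Delta_1^{=1}$, and let $\epsilon>0$ be
small and rational. All log canonical centers of
$(Y_1,\Delta_1-\epsilon V_1)$ are horizontal, and its log canonical class
is trivial on the generic fiber. By \cite[Thm.~1.1]{Bir12} or
\cite[Thm.~1.1]{HX}, it has a good minimal model $Y_2$ over $Z$, with the
same generic fiber. On $Y_2$, the divisor $-V_2$ is semiample over $Z$. It
defines a morphism to a birational model of $Z$, and we replace $Z$ by that
model. Then $V_2$ is the pullback of an effective $\Q$-Cartier divisor,
whose support we call $Z_0$.

Consider a log canonical place of $(Y_2,\Delta_2)$ whose center is not in
$V_2$. It is also a log canonical place of $(Y_2,\Delta_2-\epsilon V_2)$.
Discrepancies do not decrease in a minimal model program, so it is one of
$(Y_1,\Delta_1-\epsilon V_1)$. Hence it is horizontal.

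Finally, let $Y\to Y_2$ be a dlt modification, constructed from a log
resolution that is an isomorphism over the snc locus. The generic fiber is
already dlt, so no horizontal divisor is extracted. All exceptional
divisors therefore lie over $V_2$, and $Y$ has the stated properties.
\end{proof}

\begin{prop}\label{base}
If $V\neq\emptyset$, there is a boundary $\Delta_Z$ such that
$(Z,\Delta_Z)$ is a log Calabi-Yau pair of bounded index and
$$H_*(\D(V))\cong H_*(\D(Z,\Delta_Z)).$$
\end{prop}

\begin{proof}
Take $m$ and $Z'$ as in Lemma \ref{fiber}, with $Z'\to Z$ a log resolution
of the discriminant. Let $A\in|mM_{Z'}|$ be general, and let $\Delta_Z$ be
the pushforward of $\Theta_{Z'}+\frac1mA$. Then $\Delta_Z\ge0$, the pair
$(Z,\Delta_Z)$ is log canonical, and $m(K_Z+\Delta_Z)\sim0$.

The log canonical places of $(Z,\Delta_Z)$ are the divisors over $Z$ with
discriminant coefficient one. These are exactly the restrictions of the
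vertical log canonical places of $(Y,\Delta_Y)$. By Proposition
\ref{model}, the union of their centers is $Z_0$. So on a $\Q$-factorial
dlt modification of $(Z,\Delta_Z)$, the reduced boundary is the whole
preimage of $Z_0$.

Choose resolutions $\tilde Y\to Y$ and $\tilde Z\to Z$, with $\tilde Z$
dominating this dlt modification and with a morphism
$\tilde Y\to\tilde Z$, such that the preimages $\tilde V$ and $E$ of $Z_0$
are snc. Lemma \ref{res} gives $\D(\tilde V)\simeq\D(V)$ and
$\D(E)\simeq\D(Z,\Delta_Z)$. The general fiber is birational to a terminal
Fano variety, so it is rationally connected \cite{Zh}. Now apply
Proposition \ref{rc}.
\end{proof}

\section{Finiteness of Vertices}

\subsection{Homology}

Keep the model of Proposition \ref{model}, and write $D=\Delta_Y^{=1}$ and
$\D=\D(D)$. Let $Q\subset\D$ be the full subcomplex on the horizontal
vertices. By part (b) of that proposition, its cells are exactly those of
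the horizontal strata. So $Q$ has a bounded number of cells. The complement
$\D\setminus Q$ deformation retracts to $\D(V)$.

\begin{prop}\label{kill}
Suppose $Q\neq\emptyset$. Then a bounded positive integer kills the image
of $H_k(\D(V))\to H_k(\D)$ for every $k>0$.
\end{prop}

\begin{proof}
We may assume $V\ne\emptyset$. Take $\tilde Y$, $\tilde Z$, $\tilde V$ and
$E$ as in the last proof, and arrange that the preimage $\tilde D$ of $D$
is also snc. By Lemma \ref{res}, we may replace $D$ and $V$ by $\tilde D$
and $\tilde V$.

Let $S\subset\tilde D$ be the strict transform of a horizontal component
of $D$. It contains a multisection of bounded degree $m$. Let $W$ be a
resolution of this multisection on which the preimage $E_W$ of $E$ is snc.
We have maps
$$\D(E_W)\stackrel{a}{\longrightarrow}\D(\tilde V)
\stackrel{b}{\longrightarrow}\D(E),\qquad
i:\D(\tilde V)\hookrightarrow\D(\tilde D).$$
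By Proposition \ref{rc}, $b_*$ is an isomorphism. By Proposition
\ref{transfer}, $m!$ kills the cokernel of $b_*a_*$. Hence
$m!\,H_k(\D(\tilde V))$ lies in the image of $a_*$.

On the other hand, $E_W$ maps into $S$. So, up to homotopy, $i\circ a$
factors through the partially ordered set of strata of $\tilde D$ contained
in $S$. This set has the largest element $S$, and is therefore
contractible. Thus $i_*a_*=0$ for $k>0$.
\end{proof}

Call a collection of finitely generated abelian groups \emph{bounded} if it
contains finitely many isomorphism classes. This property passes to
subgroups and to extensions. It also passes to quotients of bounded
exponent, and to quotients by finite subgroups.

\begin{prop}\label{homology}
For log Calabi-Yau pairs of dimension at most $n$ and index $r$, the groups
$H_*(\D(X,\Delta))$ are bounded.
\end{prop}

\begin{proof}
We use induction on $n$, for all $r$ at once. The case $n=0$ is trivial.
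Let $d=\dim\D$; by (D2) we may assume $d\ge1$. By Proposition \ref{base}
and induction, $H_*(\D(V))$ is bounded. If $Q=\emptyset$, then $\D=\D(V)$
and we are done.

Otherwise, for $k>0$ consider the exact sequence
$$H_k(\D(V))\longrightarrow H_k(\D)\longrightarrow H_k(\D,\D\setminus Q).$$
The image of the first map is bounded by Proposition \ref{kill}. It
remains to bound the last group. This is the hypercohomology of the
dualizing complex of $\D$ restricted to $Q$. So there is a spectral
sequence
$$E_2^{p,q}=H^p(Q,\mathcal H_q)\ \Longrightarrow\
H_{q-p}(\D,\D\setminus Q),$$
where $\mathcal H_q$ is the $q$-th local homology sheaf of $\D$. This sheaf
is constant on each open cell $\sigma$. By (D1), its stalk there is
$$\tilde H_{q-\dim\sigma-1}\bigl(\D(S_\sigma,\Delta_{S_\sigma})\bigr),$$
where $S_\sigma$ is the corresponding stratum.

If $q<d$, the stalks are finite by (D2), and their orders are bounded by
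induction. Since $Q$ has a bounded number of cells, $E_2^{p,q}$ is finite
of bounded order.

If $q=d$, each stalk is zero or is generated by a local fundamental cycle.
A fundamental cycle restricts to a fundamental cycle on each adjacent
larger cell. So the cellular cochain complex of $\mathcal H_d$ on $Q$
consists of free groups of bounded rank, and its matrices have entries $0$
and $\pm1$. There are finitely many such complexes, so $E_2^{p,d}$ is
bounded.

Every later differential has its source or its target in a row with $q<d$,
and so has finite image. The abutment is therefore bounded.
\end{proof}

\subsection{Homotopy Types}

\begin{thm}\label{finite}
For all $n$ and $r$, the dual complexes of log Calabi-Yau pairs of
dimension at most $n$ and index $r$ have finitely many homotopy types.
\end{thm}

\begin{proof}
Let $d=\dim\D$. If $d\le1$, then $\D$ is empty, one or two points, an
interval or a circle. Assume $d\ge2$, and put $G=\pi_1(\D)$, a finite
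group.

By (D3), Proposition \ref{homology} applies to every cover of $\D$. Applied
to $H_1$, it bounds the order of every abelian subgroup of $G$. A group of
order $p^a$ has an abelian subgroup of order $p^b$ with $b(b+1)/2\ge a$.
So the Sylow subgroups of $G$ have bounded order, and hence so does $G$.
The universal cover $\tilde\D$ has bounded homology, which is finite in
degrees $0<i<d$.

Let $P_i$ be the Postnikov section of $\D$ with homotopy groups
$\pi_1,\dots,\pi_i$. We show inductively that there are finitely many
possibilities for $P_i$ when $i\le d$, and that its homotopy groups are
finite when $i<d$. Suppose this is known for $P_{i-1}$. The relative
Hurewicz theorem gives an exact sequence
$$H_{i+1}(\tilde P_{i-1})\longrightarrow\pi_i(\D)\longrightarrow
H_i(\tilde\D).$$
The first group is finite, with finitely many possibilities. So $\pi_i(\D)$
is bounded. It is finite for $i<d$, and has rank at most one for $i=d$.
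Its automorphism group is finite, so there are finitely many actions of
$G$ on it. The $k$-invariant lies in $H^{i+1}(P_{i-1};\pi_i(\D))$. This
group is finite because $P_{i-1}$ has finite homotopy groups. This
completes the induction.

Finally, suppose two $d$-dimensional complexes have the same $P_d$. The map
from the first to $P_d$ lifts to the second, and the lift is an isomorphism
on $\pi_i$ for $i\le d$. By Whitehead's theorem it is a homotopy
equivalence.
\end{proof}

\begin{cor}\label{vertices}
For each $n$, finitely many homotopy types occur as links of points in the
bases of maximal degenerations of Calabi-Yau $n$-folds. There is an integer
$N(n)$ such that each of these links has the homology of $S^{n-1}$ over
$\Z[1/N(n)]$.
\end{cor}

\begin{proof}
The link of an interior point of a $k$-cell is the join of $S^{k-1}$ with
the dual complex of a maximal pair of dimension $n-k$ and index one. That
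complex is a rational homology sphere, and Theorem \ref{finite} applies to
it.
\end{proof}

\begin{rem}
The preprint \cite{OAI} bounds the index of a log Calabi-Yau pair in terms
of its dimension and a finite set of rational coefficients. With that
result, the hypothesis on the index in Theorem \ref{finite} may be replaced
by the choice of such a set. We have not used it.
\end{rem}

\section{Four-Dimensional Bases}

In this section $(X,D)$ is a five-dimensional dlt pair with $D$ reduced and
projective, and with $K_X+D\sim0$ near $D$. We assume that $\D=\D(D)$ is
connected of pure dimension four. There are two cases of interest: the total
space of a maximal degeneration of fourfolds, and a maximal log Calabi-Yau
fivefold of index one.

The link of an edge of $\D$ is a closed orientable surface with $b_1=0$,
and so it is $S^2$. The link of a vertex is thus a closed $3$-manifold. Its
fundamental group is finite by (D3), so it is a spherical space form by
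Perelman's theorem \cite{MT}. Write $\D^\circ$ for the complement of the
vertices in $\D$.

\subsection{Excluding Singular Vertices}

\begin{prop}\label{gauge}
If $\D^\circ$ is simply connected and $H_2(\D,\Q)=0$, then $\D$ is a PL
manifold homeomorphic to $S^4$.
\end{prop}

\begin{proof}
Remove small open cones about the singular vertices. We obtain a compact,
simply connected PL $4$-manifold $N$ with $b_2(N)=0$, and we give it a
smooth structure. The torsion of $H_2(N)$ equals that of
$H^3(N)=H_1(N,\partial N)$, and this last group is free. So $H_2(N)=0$,
and $H_2(N,\partial N)=H^2(N)=0$. It follows that $H_1(\partial N)=0$.
Every boundary component is therefore the Poincar\'e sphere $P$, with one
of its two orientations.

Suppose $\partial N$ contains both $P$ and $-P$. Glue these two components
together, and do surgery on a circle generating the resulting fundamental
group $\Z$. The new manifold is again simply connected with $H_2=0$, and it
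has two fewer boundary components. If $\partial N\ne\emptyset$, we can
repeat this until we reach one of two cases.

In the first case the boundary is nonempty and all of its components have
the same orientation. Capping them with $E_8$ plumbings gives a closed,
simply connected smooth manifold with definite intersection form
$\bigoplus E_8$. This contradicts Donaldson's theorem \cite{Don}.

In the second case the boundary is $P\sqcup-P$. Drilling out an arc gives a
contractible smooth manifold bounded by $P\,\#\,{-P}$. Taubes proved that
no such manifold exists \cite[Prop.~1.7]{Tau}.

Hence $\D$ is a simply connected PL manifold with $H_2=0$. It is
homeomorphic to $S^4$ by Freedman's theorem \cite{Fr}.
\end{proof}

\subsection{Covers of the Regular Part}

For a degeneration, it is known that $\pi_1(X_t)$ surjects onto $\pi_1(\D)$
\cite{KX}. Proposition \ref{gauge} needs more than this, because a cover of
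$\D^\circ$ may be branched at the vertices. We show that the corresponding
cover of $D$ is branched only in codimension three.

\begin{lem}\label{cover}
Let $G=\pi_1(\D^\circ)$. There is a closed subset $\Gamma\subset D$ of
dimension at most one and a $G$-covering of $D\setminus\Gamma$ with the
following properties.
\begin{itemize}
\item[(a)] $\Gamma$ is disjoint from every stratum of dimension at most
three, and the covering is trivial over each such stratum.
\item[(b)] Let $T\subset X$ be a general intersection of two very ample
divisors. Then $T$ avoids $\Gamma$, and the covering is connected over
$D\cap T$.
\end{itemize}
\end{lem}

\begin{proof}
The space $\D^\circ$ deformation retracts to the order complex of the
strata of dimension at most three. Its universal cover thus assigns a free
transitive $G$-set to each such stratum, and a bijection to each inclusion
of strata. Glue the trivial coverings of these strata accordingly. We get
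a connected $G$-covering of their union $D'$.

Let $Y$ be a component of $D$, and put $D_Y=D'\cap Y$. Then $(Y,D_Y)$ is a
dlt log Calabi-Yau fourfold of index one. Let $L$ be its dual complex, and
put $G_Y=\pi_1(L)$. The variety $Y\setminus D_Y$ has Gorenstein canonical
singularities, which are Du Val in codimension two. Choose a crepant dlt
model $Y'\to Y$ that resolves these Du Val singularities generically and is
an isomorphism at the generic points of the strata \cite{BCHM}.

Apply (D3) to $Y'$, and let $\tilde Y\to Y$ be the normalization of $Y$ in
the resulting $G_Y$-extension. This cover is quasi-\'etale. The minimal
resolution of a Du Val singularity is simply connected, so the cover is
also \'etale in codimension two outside $D_Y$.

The group $G_Y$ acts freely on the dual complex $\tilde L$ of $\tilde Y$.
An element fixing a point over $D_Y$ would preserve the smallest stratum
through that point, and so would fix a point of $\tilde L$. Hence $G_Y$
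acts freely over $D_Y$, and the covering of $D_Y$ is the one defined by
$\tilde L\to L$. In particular, the branch locus $\Gamma_Y$ is disjoint
from $D_Y$ and has dimension at most one.

Induce the covering of $Y\setminus\Gamma_Y$ along $G_Y\to G$. Over $D_Y$
it agrees with the covering already constructed. These pieces glue to a
$G$-covering of $D\setminus\Gamma$, where $\Gamma=\bigcup\Gamma_Y$. This
proves (a).

For (b), $T$ has codimension two, so it misses $\Gamma$. It meets every
three-dimensional stratum. Each component of the covering over
$Y\setminus\Gamma$ is an open subset of a normal projective fourfold finite
over $Y$. The preimage of $T$ in that fourfold is an intersection of two
ample divisors, and so is connected. Now any two of these fourfolds are
joined by a chain in which consecutive members share a three-dimensional
stratum. This holds because the universal cover of $\D^\circ$ is connected
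and every smaller stratum has a connected dual cell. So the covering is
connected over $D\cap T$.
\end{proof}

\subsection{Sphere Theorems}

\begin{thm}\label{four}
Let $X_t$ be a maximal degeneration of simply connected smooth projective
fourfolds with $K_{X_t}\sim0$ and $h^{2,0}(X_t)=0$. Then its base is
homeomorphic to $S^4$.
\end{thm}

\begin{proof}
Take $(X,D)=(\X,X_0)$, working over a small disc about $t=0$. Since
$h^{2,0}=0$, we have $H_2(\D,\Q)=0$. Let $T$ be as in Lemma \ref{cover}.
It is a normal family of surfaces $T_t$ with reduced central fiber $T_0$.
By that lemma, $\pi_1(T_0)$ surjects onto $\pi_1(\D^\circ)$.

After shrinking the disc, $T$ deformation retracts to $T_0$. Since $T$ is
normal, $\pi_1(T\setminus T_0)$ surjects onto $\pi_1(T)$. The first group
is generated by $\pi_1(T_t)$ and any one loop that winds once around $t=0$.
We may take for this loop the boundary of a small disc transverse to $T_0$
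at a smooth point, and that loop is trivial in $T$. So $\pi_1(T_t)$
surjects onto $\pi_1(T_0)$.

By the Lefschetz theorem, $T_t$ is simply connected. Hence so is
$\D^\circ$, and Proposition \ref{gauge} applies.
\end{proof}

\begin{thm}\label{five}
The dual complex of a maximal log Calabi-Yau fivefold of index one is
homeomorphic to $\Sigma/G$. Here $\Sigma$ is a PL manifold homeomorphic to
$S^4$, and $G$ is a finite group of PL homeomorphisms.
\end{thm}

\begin{proof}
Start from a $\Q$-factorial dlt model. By \cite[Thm.~49]{KX}, a maximal
pair has a crepant model whose boundary is the support of an effective
ample divisor, and whose interior is an open subset of the original
interior. Let $(X,D)$ be a dlt modification of this model. Then
$X\setminus D$ is affine and $X$ is of Fano type. So $\pi_1(X^{\sm})$ is
finite \cite{Braun}.

Let $G=\pi_1(\D^\circ)$, and take $T$ as in Lemma \ref{cover}. The
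connected $G$-covering of $D\cap T$ extends to a neighborhood of $D\cap T$
in $T$. It stays connected after we remove $D$ and the singular locus,
because $T$ is normal.

Put $U=X^{\sm}\setminus D$. Then $T\cap U$ is a smooth open subset of an
affine threefold. By the Lefschetz theorems of Goresky and MacPherson
\cite[II.1.2]{GM}, a small neighborhood of infinity in that affine
threefold meets $T\cap U$ in a set with the same fundamental group as
$T\cap U$. Moreover, $\pi_1(T\cap U)=\pi_1(U)$. We obtain a surjection
$\pi_1(U)\to G$. It kills the meridians of the components of $D$, and so it
factors through $\pi_1(X^{\sm})$. In particular, $G$ is finite.

Let $(\tilde X,\tilde D)$ be the corresponding quasi-\'etale cover. It is a
maximal dlt pair of index one. Its dual complex $\Sigma$ satisfies
$\Sigma/G=\D$.

Let $S$ be a three-dimensional stratum of $D$. Its preimage is a disjoint
union of strata. Each of these meets the preimage of $T$ in a connected
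curve. By Lemma \ref{cover}(a), there are $|G|$ such curves. So $G$ acts
freely on the edges of $\Sigma$. An element preserving a cell fixes its
vertices, since they have distinct images in $\D$, and thus preserves its
edges. Hence $G$ acts freely on $\Sigma^\circ$.

So $\Sigma^\circ\to\D^\circ$ is a connected covering of degree $|G|$, and
it is the universal one. By (D2), $H_2(\Sigma,\Q)=0$. Proposition
\ref{gauge} now applies to $\Sigma$.
\end{proof}

By Example \ref{hyper}, the group $G$ cannot be omitted, even for the links
of vertices in degenerations of smooth fivefolds.

\begin{rem}
We have not shown that the action in Theorem \ref{five} is linear, and the
list in Theorem \ref{finite} is not explicit. The question of Koll\'ar and
Xu predicts that the list consists of the quotients of spheres by finite
orthogonal groups. The first undecided possibility is torsion in $H_2$ of a
simply connected five-dimensional link. Corollary \ref{vertices} confines
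such torsion to finitely many groups, but does not exclude it.
\end{rem}

\end{document}
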